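\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{case}{Case}
\newcommand{\mc}{\mathcal}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{The number of essential surfaces in hyperbolic 3-manifolds\\ and knot exteriors of given Heegaard genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a finite volume hyperbolic 3-manifold of Heegaard genus $g$ contains, up to isotopy, at most $g^{ck}$ essential surfaces of Euler characteristic at least $-k$, where $c$ is a universal constant. The bound does not involve the volume. In particular, the number of essential spanning surfaces of a hyperbolic tunnel number one knot is at most exponential in their genus, uniformly over all such knots. Exponential growth already occurs for 2-bridge knots.
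\end{abstract}

\section{Introduction}

Let $X$ be a compact, connected, orientable 3-manifold. We call $X$ \emph{hyperbolic} if its interior has a complete hyperbolic metric of finite volume. Its \emph{Heegaard genus} $g(X)$ is the least genus of a surface splitting it into two compression bodies. A properly embedded surface, possibly disconnected, is \emph{essential} if it is orientable, incompressible and boundary incompressible, and no component is a sphere or boundary parallel. If $K\subset S^3$ is a knot with exterior $X_K$, its \emph{tunnel number} is $g(X_K)-1$. A spanning surface $P\subset X_K$, orientable or not, is \emph{$\pi_1$-essential} if the frontier of its regular neighborhood $N(P)$ is essential, and \emph{unknotted} if the complement of $N(P)$ is a handlebody.

The essential surfaces of 2-bridge knots were classified by Hatcher and Thurston \cite{HT}. One consequence is that a 2-bridge knot of genus $n$, however complicated, has at most $2^{2n-1}$ minimal genus Seifert surfaces. Scharlemann \cite{Sc} proved that hyperbolic knots of genus one and tunnel number one are 2-bridge, so their surfaces are understood as well. There is no such reduction for once-punctured Klein bottles: Ram\'{\i}rez-Losada and Valdez-S\'anchez \cite{RV} found hyperbolic tunnel number one knots that bound them and are not even $(1,1)$-knots. This leads to the question of how much control the tunnel number exerts over essential surfaces in general.

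Three kinds of bounds are known. Some hold for the smallest surfaces only; for instance, a hyperbolic knot has at most six Seifert Klein bottles of a given slope \cite{V}. Eudave-Mu\~noz and Shor \cite{ES}, following Freedman and Freedman \cite{FF}, bounded the number of \emph{disjoint} nonparallel surfaces in terms of their topology and the Heegaard genus. For surfaces that are allowed to intersect, the known estimates depend on the crossing number \cite{HTT,PT} or on the volume. The most general is due to Lackenby and Tsvietkova \cite{LT}: a hyperbolic $X$ contains at most $(c_1\operatorname{vol}X)^{c_2k}$ essential surfaces with $\chi\ge -k$. We replace the volume in this estimate by the Heegaard genus.

\begin{thm}\label{main}
There is a constant $c$ such that, for all $k\geq1$, a hyperbolic 3-manifold of Heegaard genus $g$ contains at most $g^{ck}$ isotopy classes of essential surfaces with $\chi\ge-k$.

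In particular, up to isotopy, a hyperbolic knot of tunnel number $t$ has
\begin{enumerate}
\item[(a)] at most $(t+1)^{ck}$ essential surfaces with $\chi\geq-k$ in its exterior, counting closed surfaces and all boundary slopes;
\item[(b)] at most $(t+1)^{cn}$ $\pi_1$-essential spanning surfaces with first Betti number at most $n$;
\item[(c)] at most $(n+1)^{cn}$ such spanning surfaces that are unknotted, whatever the value of $t$.
\end{enumerate}
\end{thm}

\begin{proof}
Lemma~\ref{final} treats connected surfaces. By (W1) below, a disconnected surface is determined by its components, and distributing the Euler characteristic among them costs a factor of at most $2^k$. This gives the first claim and (a). For (b), apply (a) to the frontier of $N(P)$, which leaves at most two possibilities for $P$, and enlarge $c$. If $P$ is unknotted then $K$ lies on the Heegaard surface $\partial N(P)$, so $g(X_K)\le n+1$, and (c) follows.
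\end{proof}

The Heegaard genus is at most a constant times the volume \cite[Section 5.11]{Th}, so Theorem~\ref{main} implies the theorem of \cite{LT}. On the other hand, the volume is unbounded already in Heegaard genus two.

The type of growth is optimal in each variable. For $g=2$, the 2-bridge knot obtained by plumbing $2n$ bands with two full twists each has $2^{k}$ Seifert surfaces with $\chi=-k=1-2n$ \cite{HT}. For fixed $k$, take the $m$-fold cyclic cover of the exterior of the nonfibered knot $5_2$. It has Heegaard genus $O(m)$ and contains $m$ disjoint nonparallel once-punctured tori, hence at least $\binom mk$ essential surfaces with $\chi=-k$. Hyperbolicity cannot be dropped \cite{Ei}, and neither can the dependence on $t$ in (b) \cite{Ts}. We make no claim about one-sided surfaces that are not $\pi_1$-essential.

Section~\ref{sec2} collects background and chooses a least weight representative of each surface. As in \cite{LT}, an area bound is converted into a weight bound in a triangulation of the thick part. In Section~\ref{sec3} we show that a definite proportion of any family of essential surfaces have a curve in common, and deduce the estimate $(gk)^{Ck}$. In Section~\ref{sec4} we use a sweepout to cut large surfaces into pieces of size polynomial in $g$, which removes $k$ from the base.

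\section{Preliminaries}\label{sec2}

The letter $C$ denotes a universal constant, which may change from one occurrence to the next. Upper bounds $g,h$ for Heegaard genera are always at least $2$.

\subsection{Essential surfaces}

We use the following standard facts. The first two are due to Waldhausen \cite{W}.
\begin{enumerate}
\item[(W1)] In a hyperbolic manifold, properly homotopic connected essential surfaces are isotopic, and if they are disjoint they are parallel. An essential surface is determined up to isotopy by the isotopy classes of its components, counted with multiplicity.
\item[(W2)] A connected two-sided incompressible surface with $\chi<0$ in a product $Z\times I$, disjoint from $Z\times\partial I$, is isotopic to a level.
\item[(W3)] In a hyperbolic manifold, a connected two-sided incompressible surface is essential iff it has $\chi<0$.
\end{enumerate}
Now let $U$ be a solid torus or a product $T^2\times I$, and fix $n$ disjoint curves on one component $T$ of $\partial U$. A connected two-sided incompressible surface in $U$ which meets $T$ is a disk, an annulus parallel into $T$, or a \emph{spanning} annulus. A system of these is determined by recording, for each curve bounding an annulus, whether that annulus is spanning and, if not, on which side it is parallel into $T$. Hence:
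\begin{enumerate}
\item[(W4)] The $n$ curves bound at most $3^n$ such systems, up to isotopy fixing $T$.
\end{enumerate}
A simple closed curve in a surface is \emph{nonperipheral} if it neither bounds a disk nor is parallel to the boundary.

\subsection{Heegaard genus under cutting and drilling}

Let $g(M,\partial)$ be the least genus of a splitting of $M$ with all of $\partial M$ on one side. If $\partial M$ consists of tori, there are at most $2g(M)$ of them, and $g(M,\partial)\le3g(M)$. The next lemma is the part of Schultens' genus formula that we need.

\begin{lem}[\cite{Sch}]\label{cut}
Let $M$ be compact, orientable and irreducible, with empty or toral boundary. Let $M^1,\dots,M^r$ be the pieces obtained by cutting along an essential surface $Q$, and let $n_j$ be the largest number of disjoint nonparallel essential annuli in $M^j$. Then
\[
\sum_j g(M^j,\partial)\le C\Bigl(g(M,\partial)+r+|\chi(Q)|+\sum_j n_j\Bigr).
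\]
\end{lem}

\begin{lem}\label{drill}
Let $X$ be hyperbolic with $g(X)\le g\le v$. If $L$ consists of at most $v$ closed geodesics, each shorter than $v^{-3}/C$, then its exterior is hyperbolic, of Heegaard genus at most $g+|L|$.
\end{lem}

\begin{proof}
The exterior is hyperbolic \cite{Ko}. When the total length $\ell$ of $L$ is small, the square of the normalized length of each meridian is at least $2\pi/\ell-17$; this estimate of Hodgson--Kerckhoff type is in \cite[Section 6]{FPS}. For large $C$, the meridians therefore have length greater than $8\pi v$ on disjoint cusp tori.

Futer and Purcell \cite[Theorem 1.1]{FP} show that if some cusps are filled along slopes longer than $2\pi(2h-1)$, then each core is isotopic into any genus $h$ Heegaard surface of the result. Removing such a core raises the genus by at most one. Apply this to the components of $L$ one at a time.
\end{proof}

\subsection{Cells}\label{cells}

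Fix a sufficiently small Margulis constant. The \emph{thin cells} of a hyperbolic manifold $X$ are its cusps, regarded as collars of $\partial X$, and its Margulis tubes of radius at least $1$. The closure $X^0$ of their complement is connected and has uniformly bounded geometry. It therefore has a smooth triangulation whose tetrahedra are uniformly bilipschitz to a fixed Euclidean one, and are small compared with the injectivity radius (cf \cite{Th,Br}). Let $\Gamma$ be its 1-skeleton.

A \emph{cell} is a tetrahedron or a thin cell, and two cells are \emph{adjacent} if they intersect. Each tetrahedron is adjacent to at most $C$ cells. Each torus of $\partial X^0$ is flat, with systole at least $1/C$. The boundary of a tube contains a loop of length at most $C$ which is nontrivial in the tube, and every meridian must meet this loop.

\subsection{Minimizers and petals}

Assign to the edges $e$ of $\Gamma$ rationally independent numbers $\omega(e)\in[1,2]$. The \emph{weight} of a proper map $f$ of a surface, transverse to $\Gamma$, is $\omega(f)=\sum_e\omega(e)|f^{-1}(e)|$. It determines all the numbers $|f^{-1}(e)|$.

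A \emph{minimizer} is a connected essential surface which has least weight among all maps in its proper homotopy class, meets $X^0$ in a normal surface, and meets the thin cells in disks and incompressible annuli.

\begin{lem}\label{exist}
Every connected essential surface is isotopic to a minimizer.
\end{lem}

\begin{proof}
Let $f$ have least weight in the homotopy class. We use the following theorem of Jaco and Rubinstein \cite{JR}, based on \cite{FHS}: in any triangulation of $X$, the least number of intersections with the 1-skeleton in this class is attained by an embedding. (A double cover of a one-sided surface is perturbed to an embedding.)

Thicken each edge $e$ of $\Gamma$ to the suspension of a small disk $D_e$, with poles at the ends of $e$, so that $f$ crosses it in level disks. Triangulate the rest of $X$. For large $N$, triangulate $D_e$ with $\lfloor N\omega(e)\rfloor$ interior vertices, without changing its boundary, and suspend. Then $f$ meets the new 1-skeleton in $N\omega(f)+O(1)$ points, so some embedding does no worse.

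Each interior vertex of $D_e$ gives a path isotopic to $e$ within the suspension. Choose the path meeting the embedding least often and move it onto $e$. This yields an embedding of weight at most $\omega(f)+O(1/N)$. Weights form a discrete set, so for large $N$ its weight is $\omega(f)$. It lies in the given isotopy class by (W1). The usual normalization, together with surgeries in the thin cells, does not increase weight and produces a minimizer.
\end{proof}

Let $S$ be a minimizer and $V$ a set of thin cells. Remove from $S$ the annuli in which it meets cells of $V$. The remaining components are the \emph{$V$-petals} of $S$. They are $\pi_1$-injective in $X$, and the cells outside $V$ met by a petal form a connected set under adjacency. A petal with $n$ normal disks has $|\chi|\le4n$ and at most $4n$ boundary curves.

Let $X_V$ be the complement of slightly shrunken copies of the cells in $V$. A $V$-petal with no meridian disk in a cell of $V$ may be regarded as properly embedded in $X_V$.

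\begin{lem}\label{petal}
\begin{enumerate}
\item[(a)] Every petal $P$ satisfies $\chi(P)<0$ and $\omega(P)\le C|\chi(P)|$. In particular this holds for $S$ itself.
\item[(b)] If two $V$-petals, possibly of different minimizers, lie in $X_V$ and are isotopic there, then they meet $X^0$ in the same normal surface.
\end{enumerate}
\end{lem}

\begin{proof}
A homotopy of $P$ which keeps its boundary inside the thin cells extends to a homotopy of $S$, with no change of weight outside $P$. So no such homotopy lowers $\omega(P)$. In (b) the two petals therefore have equal weights, hence equal edge intersection numbers, and these determine an embedded normal surface.

An annular petal could be homotoped into a thin cell, lowering its weight to zero. Thus $\chi(P)<0$. Triangulate $P$ with at most $C|\chi(P)|$ triangles. Move its boundary onto the cores of the tubes or far into the cusps, and straighten the triangles. The resulting map has area at most $C|\chi(P)|$.

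Cover $X^0$, with bounded overlap, by small balls of a fixed radius. For each ball take three bump vector fields which form a frame on it, and call all these fields $Z_i$. Let the $\xi_i$ be independent and uniform in a small fixed interval. Then $p\mapsto\exp_p\sum\xi_iZ_i(p)$ is a uniformly bilipschitz diffeomorphism, and the image of each point of $\Gamma$ has probability density at most $C$. By the area formula, the expected number of intersections of the image of an edge with the straightened surface is at most $C$ times the area of the surface near that edge. Summing over the edges and applying the inverse of a suitable diffeomorphism gives a map of weight at most $C|\chi(P)|$.
\end{proof}

\section{Curves shared by many surfaces}\label{sec3}

We say that a surface \emph{carries} a link $\Lambda$ if it can be isotoped to contain $\Lambda$ as a system of pairwise nonparallel, nonperipheral curves. In the first two subsections $Y$ is hyperbolic with $g(Y)\le h$, and all surfaces $P_i$ are connected and essential with $\chi\ge-k$.

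\subsection{Disjoint surfaces}

\begin{lem}\label{three}
There is $m\le(hk)^C$ with the following property. Let $P_1,\dots,P_m\subset Y$ be disjoint and pairwise nonparallel.
\begin{enumerate}
\item[(a)] They are not all pairs of pants.
\item[(b)] Suppose none is a pair of pants. Then, after renumbering, there is an embedded annulus $A$ joining $P_1$ to $P_2$, with interior disjoint from $P_1\cup P_2$, such that some core of $A$ lies in $P_3$ and $P_3$ carries that core.
\end{enumerate}
\end{lem}

\begin{proof}
Untelescope a minimal genus splitting into a strongly irreducible generalized Heegaard splitting \cite{ST}, and let $\Sigma$ be the union of its thick and thin surfaces. The total genus of $\Sigma$ is polynomial in $h$ (see \cite[Section 3]{La}). The surface $F=\bigcup P_i$ can be isotoped to meet $\Sigma$ in curves essential in both \cite{Sch}; do this with as few curves as possible.

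The curves of $F\cap(\Sigma\cup\partial Y)$ fall into parallel families in $\Sigma\cup\partial Y$. Enclose each family in an annulus, called a \emph{band}. Some $b\le h^C$ bounds the numbers of bands, of compression bodies, and of components of $\Sigma$.

\begin{case}
Some band contains nonperipheral curves of three different $P_i$.
\end{case}

Take a minimal subannulus of the band meeting all three. Its ends lie on two of them, and its interior meets only the third. This is the annulus in (b). The case cannot occur for pairs of pants.

\begin{case}
No band does.
\end{case}

Discard the at most $2b$ surfaces having a nonperipheral curve on $\Sigma$. Discard also the closed surfaces missing $\Sigma$; they are parallel to thin surfaces, so there are at most $b$. Each remaining $P_i$ is cut by $\Sigma$ into annuli and one further piece, its \emph{core} $P_i^\circ$. At least $(m-3b)/b$ cores lie in a single compression body $H$.

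On each component of $\partial_-H$ choose a curve which essentially intersects every curve of that component homotopic in $H$ to a band of $\partial H$. Let $\mc D$ consist of a complete system of disks for $H$ and disjoint spanning annuli over the chosen curves. Then $\partial\mc D$ crosses every band of $\partial H$. Choose $\mc D$ with the fewest such crossings, and remove the trivial circles of $\mc D\cap F$. We have:
\begin{enumerate}
\item[(i)] Every arc of $\mc D\cap P_i^\circ$ is essential in $P_i^\circ$. Otherwise surgery along an outermost arc would give a system $\mc D$ with fewer crossings.
\item[(ii)] No arc of $\mc D\cap F$ cuts off from $\mc D$ a bigon whose other side lies in a band. An outermost such bigon would boundary compress a piece of $F$ across an annulus. That piece would be a boundary parallel annulus, contrary to the minimality of $|F\cap\Sigma|$.
\end{enumerate}

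Assign to each core the band with the most crossings among those it meets. At least $m'=(m-3b)/b^2$ cores receive the same band, say with $x$ crossings. Keep only these cores. They meet $\mc D$ in at least $m'x/2$ arcs. The endpoints of the arcs divide $\partial\mc D$ into segments, of which at most $bx$ are not contained in a band.

Ignore components of $\mc D$ without arcs, and cut the others along the arcs. If a resulting region $R$ has $a(R)$ sides on arcs, then $\sum_R(\chi(R)-a(R)/2)\ge0$. Only bigons contribute positively, and by (ii) there are at most $bx$ of them. The regions contributing negatively therefore have at most $3bx$ sides on arcs in all. Thus all but $6bx$ sides of arcs belong to rectangles whose other two sides lie in bands. These rectangles join the arcs into at most $3bx$ stacks, so some stack has at least $m'/(6b)$ arcs.

The endpoints along one side of a stack lie on distinct curves, and each core has at most $k+2$ boundary curves. Choose $m$ so that $m'>12b(k+2)$. Then some stack involves three cores. A minimal such substack is a rectangle $\rho$ running, after renumbering, from $P_1^\circ$ to $P_2^\circ$ and crossing only $P_3^\circ$ among the cores kept. Its other sides cross subannuli $B,B'$ of bands, which are equal or disjoint.

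No annular piece of $F$ meets $\rho$. Indeed, an arc with both ends on one side of $\rho$ is excluded by (ii). An arc joining the two sides would make the loops around $B$ and $B'$, joined across $\rho$, commute; by (i) they do not commute in $\pi_1(P_1)$.

A regular neighborhood of $\rho\cup B\cup B'$ in $H$ is therefore a product of a pair of pants with an interval. It joins $P_1$ to $P_2$ and meets $P_3$ in levels, which are $\pi_1$-injective by (i). If all the $P_i$ were pairs of pants, $P_1$ and $P_3$ would be properly homotopic, contrary to (W1). This proves (a). If $P_3$ is not a pair of pants, some frontier curve of a level is nonperipheral in $P_3$, and the vertical annulus over it proves (b).
\end{proof}

The shared curve can be taken from a short list which does not depend on $P_3$.

\begin{lem}\label{list}
For disjoint $P_1,P_2$ there is a set $\mc K(P_1,P_2)$ of at most $Ck$ knots, depending only on the isotopy classes of $P_1$ and $P_2$, such that any $P_3$ as in Lemma~\ref{three}(b) carries a member of it.
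\end{lem}

\begin{proof}
Cut $Y$ along $P_1\cup P_2$ and take the characteristic submanifold \cite{JS} relative to the copies of these surfaces. It meets them in a subsurface. Let $\mc K(P_1,P_2)$ consist of the boundary curves of this subsurface, up to isotopy, together with one nonperipheral curve from each of its components that has one.

The annulus $A$ can be isotoped into the characteristic submanifold. If its core is isotopic to one of the boundary curves, we are done. Otherwise $A$ is vertical over a nonperipheral curve of $Z$ in a product component $Z\times I$. That curve cannot be homotoped out of $Z\times I$ in the cut manifold, so $P_3$ cannot be isotoped off $Z\times I$. After minimizing its intersection with the frontier, $P_3$ contains a level copy of $Z$ by (W2). So it carries the curve chosen in $Z$.
\end{proof}

\subsection{Arbitrary families}

\begin{lem}\label{popular}
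\begin{enumerate}
\item[(a)] $Y$ contains at most $h^C$ essential pairs of pants, up to isotopy.
\item[(b)] Consider a nonempty finite list, possibly with repetitions, of connected essential surfaces in $Y$ with $\chi\ge-k$, none a pair of pants. Then some link with $d\ge1$ components is carried by a proportion at least $(hk)^{-Cd}$ of the list.
\end{enumerate}
\end{lem}

\begin{proof}
Fix one minimizer in each isotopy class. Say that it \emph{uses} a tetrahedron if it meets it, and uses a thin cell if it has a nonspanning annulus there. By Lemma~\ref{petal}(a) it uses at most $Ck$ cells, and the core of each nonspanning annulus is nonperipheral. Take $m$ from Lemma~\ref{three}, and put $\eta=1/(C(h+k)m^2)$ with $C$ large. We prove (b) first.

Suppose a thin cell is used by a proportion at least $\eta$. The annuli there have boundary slopes of length at most $Ck$, and there are at most $Ck^2$ such slopes. So one knot is carried by a proportion at least $\eta/(Ck^2)$.

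Suppose a tetrahedron is used by a proportion at least $\eta$. For each surface $P$ using it, take a petal $\Pi$ through it, relative to the set of all thin cells. The normal surface $\Pi\cap X^0$ is connected. If $|\chi(\Pi)|=r$, it has weight at most $Cr$, so there are at most $C^r$ possibilities for it. Fix a pants decomposition, including the boundary curves, of each possible $\Pi$. Select from it a maximal system of curves that are nonperipheral and nonparallel in $P$. There are at most $C^r$ selections. Each has $d\ge\max(1,r-1)$ curves, because $P$ is not a pair of pants. Since $\sum_r2^{-r}=1$, for some $r$ one such link is carried by a proportion at least $\eta\,2^{-r}C^{-r}$. As $r\le2d$, this suffices.

Finally, suppose every cell is used by a proportion less than $\eta$. Choose $m$ members of the list independently at random. With probability at least $1/2$, no two use the same cell and none uses a cusp. They are then pairwise nonisotopic and disjoint in $X^0$. They can also be made disjoint in the thin cells: a cusp contains only disks and spanning annuli, and a tube contains annuli of at most one of them.

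By Lemmas~\ref{three} and \ref{list}, one of them then carries a knot from the set $\mc K$ of two others. By symmetry, with probability at least $1/(2m^3)$ the first two can be made disjoint and the third carries a knot from their set. Fix the first two so that the conditional probability is at least this large. Then one knot is carried by a proportion at least $1/(Ckm^3)$. This proves (b).

For (a), apply the same argument, with $k=1$, to a finite set of nonisotopic pairs of pants. They use no thin cells, and the last alternative contradicts Lemma~\ref{three}(a). So a proportion at least $\eta$ of them meet one tetrahedron. At most $C$ can do so, by Lemma~\ref{petal}(a).
\end{proof}

\subsection{A first estimate}

We will repeatedly drill out the links given by Lemma~\ref{popular}. The next lemma keeps this process under control.

\begin{lem}\label{jsj}
Let $X$ be hyperbolic with $g(X)\le g$. Let $L$ be a system of nonparallel nonperipheral curves on a connected essential surface $S$ with $\chi\geq-k$. There is a hyperbolic submanifold $Y\subset X\setminus L$, depending only on $L$, such that:
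\begin{enumerate}
\item[(a)] the complement of $Y$ consists of solid tori and collars of $\partial X$;
\item[(b)] after an isotopy fixing $L$, the surface $S\cap Y$ is essential and the rest of $S$ consists of incompressible annuli;
\item[(c)] $g(Y)\le(gk)^C$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $M$ be the exterior of $L$. It is irreducible, and $S\cap M$ is essential in it. An incompressible torus $T\subset M$ which misses $S$ is incompressible in $X$, and so is boundary parallel in $M$. Thus an essential $T$ meets $S$ in curves nontrivial in $X$. It cannot lie in a ball, so in $X$ it bounds a solid torus or a collar of a boundary torus.

For the tori of the JSJ decomposition of $M$ these regions are disjoint or nested, since $\pi_1(X)$ is nonabelian. Remove the maximal ones from $M$, along with collars of the remaining tori of $\partial X$, to obtain $Y$. It is a single JSJ piece whose group maps onto $\pi_1(X)$, so it is hyperbolic. Put $S\cap M$ in minimal position with $\partial Y$. The pieces of $S$ outside $Y$ have abelian groups, so (b) holds. Since $L$ consists of cores of these annuli, the pieces of $M$ outside $Y$ are Seifert fibered over planar surfaces, each with at most one singular fiber.

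For (c), first cut $X$ along $S$. The boundaries of disjoint essential annuli in the pieces lie in at most $C(g+k)$ isotopy classes of curves. The annuli joining two given classes are vertical in a solid torus or a thickened torus, because $X$ is hyperbolic, so at most $C$ of them are nonparallel. By Lemma~\ref{cut}, the pieces have handle decompositions with at most $(gk)^C$ one-handles. Regluing along $S\cap M$ adds one 1-handle for each component, and otherwise only handles of higher index. So $g(M,\partial)\le(gk)^C$.

Now apply Lemma~\ref{cut} to the essential tori of $\partial Y$ in $M$. The Seifert pieces contain at most $C(g+k)$ disjoint nonparallel essential annuli, and $Y$ contains none.
\end{proof}

\begin{lem}\label{weak}
A hyperbolic manifold $X$ with $g(X)\le g$ contains at most $(gk)^{Ck}$ connected essential surfaces with $\chi\ge-k$, up to isotopy.
\end{lem}

\begin{proof}
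Start with a finite family of nonisotopic such surfaces and with $L=\emptyset$. At each stage we have a subfamily whose members all contain $L$ as in Lemma~\ref{jsj}. Let $Y$ be the corresponding submanifold.

Suppose that for at least half of the members $S$, some component of $S\cap Y$ is not a pair of pants. Apply Lemma~\ref{popular}(b) to these components, one for each $S$. Isotopies of $Y$ extend to isotopies of $X$ fixing $L$. So we can add $d\ge1$ curves to $L$ while keeping a proportion at least $(gk)^{-Cd}$ of the subfamily.

Since $L$ has at most $3k/2$ components, the process stops. At that point, for a proportion at least $(gk)^{-Ck}$ of the original family, $S\cap Y$ consists of at most $k$ pairs of pants. By Lemma~\ref{popular}(a) and (W1), there are at most $(gk)^{Ck}$ such surfaces in $Y$. By (W4), each extends over $X$ in at most $3^{3k}$ ways.
\end{proof}

\section{The exponential bound}\label{sec4}

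Fix a hyperbolic $X$ with $g(X)\le g$, and its cells and weights. Lemma~\ref{weak} is already of the required form when $k\le g^3$. We will describe an arbitrary minimizer by pieces of about that size.

\subsection{Arranging the cells along a line}

The use of sweepouts of small area to constrain the geometry of $X$ follows \cite{BCW}.

\begin{lem}\label{order}
The vertices of $\Gamma$ can be numbered so that, for every $i$, at most $Cg$ edges join the first $i$ vertices to the others.
\end{lem}

\begin{proof}
Suppose first that $X$ is closed. By the Simon--Smith theorem \cite{CD} and Ketover's genus bound \cite[Theorem 1.2]{Ke}, the min-max width of a genus $g$ Heegaard splitting is $\sum n_j\operatorname{area}(F_j)$, for minimal surfaces $F_j$ with $\sum n_j|\chi(F_j)|\le2g$. By Gauss--Bonnet it is at most $4\pi g$. So there are regions $H_t$, varying continuously in measure from empty to all of $X$, with boundary area at most $5\pi g$. If $X$ has cusps, long Dehn fillings have genus at most $g$ and contain 2-bilipschitz copies of the 1-neighborhood of $X^0$ \cite{Th}, and we restrict their regions $H_t$.

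Center at each vertex an embedded ball of a fixed radius, much larger than the edges. Let $A_t$ be the set of vertices whose ball has more than half of its volume in $H_t$. Write $\delta(A)$ for the number of edges leaving a set $A$. By the relative isoperimetric inequality, $\partial H_t$ has area at least $1/C$ near any edge leaving $A_t$, and near any vertex whose ball is exactly bisected. There are thus at most $Cg$ of each at any time. It follows that we can pass from the empty set to the full vertex set, changing one vertex at a time, with $\delta\le Cg$ throughout.

We make the sequence increasing by the argument of Bienstock and Seymour \cite{BS}. Allow each step to add at most one vertex and delete any number. Choose such a sequence $(A_i)$, with the same bound on $\delta$, minimizing first $\sum(\delta(A_i)+1)$ and then $\sum|A_i|$. We have $\delta(A_{i-1}\cup A_i)\ge\delta(A_i)$, or else the union could replace $A_i$. By submodularity $\delta(A_{i-1}\cap A_i)\le\delta(A_{i-1})$, so the intersection could replace $A_{i-1}$. Minimality gives $A_{i-1}\subset A_i$.
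\end{proof}

Extend the numbering linearly over the tetrahedra to a function $\varphi\colon X^0\to\mathbb R$. To each cell $x$ associate the interval $I_x=\varphi(x\cap X^0)$. Adjacent cells have intersecting intervals. By Lemma~\ref{order} there is an integer $w\le Cg$ such that
\begin{equation}\label{width}
\text{every point of $\mathbb R$ lies in at most $w$ of the intervals $I_x$.}
\end{equation}

\subsection{Fragments}

Put $v=\max(5w,4g^3)$. Call a cell \emph{deep} if it is a cusp, or a tube whose core satisfies the length bound of Lemma~\ref{drill} for this $v$. Call all other cells \emph{shallow}. For any set $V$ of at most $v$ deep cells, $X_V$ is hyperbolic and
\begin{equation}\label{gv}
g(X_V)\le g+|V|.
\end{equation}
A Margulis tube with core length $\ell$ and radius $r$ has $\ell\cosh r\le C$, so its boundary has area at most $C/\ell$. Hence every shallow cell is adjacent to at most $\Delta=Cg^9$ cells.

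For a minimizer $S$, let $\supp S$ be the set of cells it meets. Given a set $Z$ of cells, a \emph{$Z$-fragment} of $S$ is a component $D$ of $\supp S\setminus Z$ under adjacency. Its \emph{size} is the sum, over $x\in D$, of the number of components of $S\cap x$. In the next two lemmas $Z$ is fixed, $|Z|\le4w$, and $S$ ranges over all minimizers, of any Euler characteristic.

\begin{lem}\label{small}
If $j\le g^3$, at most $g^{Cj}$ sets of cells occur as $Z$-fragments of size $j$.
\end{lem}

\begin{proof}
Let $D$ be such a fragment. Let $D_0$ be the smallest subset of $D$ containing every cell of $D$ adjacent to a shallow cell of $Z\cup D_0$. Its cells can be listed with at most $(4w+j)\Delta$ choices at each step. So there are at most $g^{Cj}$ possibilities for $D_0$.

Let $V$ be the set of deep cells in $Z\cup D_0$. A $V$-petal which meets a cell of $D\setminus D_0$ meets only cells of $(D\setminus D_0)\cup V$. These petals determine $D\setminus D_0$, and together they have at most $j$ normal disks.

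Let $P$ be one of them, with $n$ normal disks. Let $V'\subset V$ be the set of cells containing the removed annuli adjacent to $P$. Then $|V'|\le4n\leq v$, so there are at most $g^{Cn}$ choices of $V'$. Moreover $P$ is a $V'$-petal. It has no meridian disk in a cell of $V'$, since $S$ has incompressible annuli there. So $P$ is essential in $X_{V'}$.

By \eqref{gv} and Lemma~\ref{weak}, there are at most $g^{Cn}$ possibilities for the isotopy class of $P$ in $X_{V'}$. By Lemma~\ref{petal}(b), this class determines the cells met by $P$. Multiply over the petals, and sum over the at most $2^j$ sequences of numbers $n$.
\end{proof}

For large $j$ we show that all fragments together occupy few cells. The first step of the proof is a form of the quasi-wideness argument from the theory of sparse graphs \cite{NO}.

\begin{lem}\label{kernel}
Let $\mc U(Z,j)$ be the union of all $Z$-fragments of size at most $j$. Then $|\mc U(Z,j)|\le(gj)^{Cg^2}$.
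\end{lem}

\begin{proof}
Put $m=g^{C_1g}$, where $C_1$ is a large integer, and suppose that $|\mc U(Z,j)|\ge(4mj)^{w+1}$. It suffices to derive a contradiction.

\emph{Step 1: scattered cells.} Mark distinct points $p_y\in I_y$, one for each $y\in\mc U(Z,j)$. Start with $J=\mathbb R$ and $R=\emptyset$, and let $a$ denote the number of marked points in $J$. If some cell $x\notin R$ has at least $a/(4mj)$ of these points in its interval, add $x$ to $R$ and replace $J$ by $J\cap I_x$. The intervals of all cells in $R$ contain $J$. By \eqref{width}, the process stops with $|R|\le w$ and $a\ge4mj$.

Choose disjoint closed intervals $J_1,\dots,J_m\subset J$, each with $\lfloor a/m\rfloor$ marked points. Let $y_i$ be the cell of a middle marked point of $J_i$. The intervals of a connected set of at most $j$ cells outside $R$ cover fewer than $a/(4m)$ marked points of $J$. If the set contains $y_i$, all these intervals therefore lie in $J_i$.

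\emph{Step 2: disjoint petals.} Discard the indices with $y_i\in R$. For each other $i$, choose a minimizer $S_i$ with a $Z$-fragment of size at most $j$ containing $y_i$. Let $E_i$ be the component of $\supp S_i\setminus(Z\cup R)$ containing $y_i$. Its intervals lie in $J_i$, so the $E_i$ are disjoint.

After discarding at most $5w\Delta$ more indices, no $E_i$ is adjacent to a shallow cell of $Z\cup R$. Let $V$ be the set of deep cells of $Z\cup R$. A $V$-petal $P_i$ of $S_i$ which meets $y_i$ then meets only cells of $E_i\cup V$. By Section~\ref{cells}, all meridians of a given tube meet a fixed set of at most $C$ tetrahedra. So after discarding $Cw$ more indices, no $P_i$ has a meridian disk in a cell of $V$.

The remaining $P_i$ can be realized disjointly in $X_V$. They are essential, and pairwise nonisotopic by Lemma~\ref{petal}(b).

\emph{Step 3: small separating surfaces.} Choose a noninteger $t$ in each gap between consecutive $J_i$. The level $\varphi^{-1}(t)$ consists of at most $w$ normal disks and misses the $P_i$. In a thin cell outside $V$ which it meets, cap it with the part of the boundary torus where $\varphi\le t$, pushed in further for larger $t$. No $P_i$ meets such a cell. In the cells of $V$, cap trivial curves with disks and extend the others vertically to $\partial X_V$, as for the petals.

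This gives disjoint two-sided surfaces $Q_t\subset X_V$, missing the $P_i$, with first Betti numbers at most $Cw$. Each is zero in $H_2(X_V,\partial X_V;\mathbb Z_2)$. If $t$ lies between $J_i$ and $J_l$, then a path in $X^0$ from $P_i$ to $P_l$ crosses $Q_t$ an odd number of times, and hence so does any such path in $X_V$.

Compress $\bigcup Q_t$ as far as possible in the complement of the $P_i$. As the $P_i$ are incompressible, the result is incompressible in $X_V$. Discard spheres and boundary parallel components, which cut off regions containing no $P_i$. We obtain an essential surface $Q$ which still separates any two of the $P_i$, and whose components have $\chi\ge-Cw$.

By \eqref{gv} and Lemma~\ref{weak}, the components of $Q$ fall into at most $N=g^{Cg}$ parallel classes. A petal lying between two parallel components is isotopic to them by (W2), so there are at most $N$ such petals. There are at most $N+1$ other complementary regions, each containing at most one petal. Thus $m\le2N+1+Cw\Delta$, which is false for large $C_1$.
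\end{proof}

\subsection{Encoding a surface}

\begin{lem}\label{final}
$X$ contains at most $g^{Ck}$ connected essential surfaces with $\chi\ge-k$, up to isotopy.
\end{lem}

\begin{proof}
Represent each isotopy class by a minimizer $S$. It has weight at most $Ck$. Given $\supp S$, there are at most $C^k$ possibilities for its edge intersection numbers, hence for $S\cap X^0$. By (W4), there are then at most $C^k$ possibilities for $S$. So it suffices to encode $\supp S$ in $Ck\log g$ bits. This set is an $\emptyset$-fragment of size $n\le Ck$.

We encode a $Z$-fragment $D$ of size $j$ recursively, assuming that $Z$ is known and $|Z|\le4w$. First record $j$, using $C\log(2j)$ bits. If $j\le g^3$, record $D$ using $Cj\log g$ bits, by Lemma~\ref{small}.

Suppose $j>g^3$. Choose $s\in\mathbb R$ so that, on each side of $s$, the cells of $D$ whose intervals lie strictly on that side have total size at most $j/2$. Similarly choose $s'$ with at most $2w$ cells of $Z$ strictly on each side. Let $B$ be the set of cells of $D$ whose intervals contain $s$ or $s'$. Let $Z^-$ be obtained from $Z\cup B$ by deleting the cells of $Z$ strictly to the right of $s'$, and define $Z^+$ symmetrically. By \eqref{width}, $|B|\le2w$ and $|Z^\pm|\le4w$.

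Each component of $D\setminus B$ lies on one side of $s$, so it has size at most $j/2$. It also lies on one side of $s'$, so it is a $Z^-$-fragment or a $Z^+$-fragment. Record $B\subset\mc U(Z,j)$ and the sets $Z^\pm$. By Lemma~\ref{kernel}, this takes $Cg^3\log(gj)$ bits. Then encode the components in turn, using a bounded number of extra bits for each sign and for the end of the list.

Sizes at least halve at each step of the recursion. So the fragments that occur with sizes in $[2^a,2^{a+1})$ are disjoint, and there are at most $n/2^a$ of them. The terminal fragments are also disjoint. The total number of bits is therefore at most
\[
Cn\log g+C\sum_{a\ge0}\frac n{2^a}(a+1)+C\sum_{2^{a+1}>g^3}\frac n{2^a}\,g^3(a+\log g)\le Cn\log g. \qedhere
\]
\end{proof}

\end{document}
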